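\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\begin{abstract}
We consider the focusing energy-critical Schr\"odinger equation near its ground state $W$ in dimensions $n\geq 7$. We show that a solution which stays close in $\dot H^1$ to the orbit of $W$ throughout its forward lifespan is global and resolves into one soliton and a free wave. The scale and the velocity of the soliton converge. No symmetry, decay or spectral hypothesis is needed when $n\geq 9$. When $n=7,8$ we assume that the data are even or obey a mass bound. The data of these solutions form a graph of codimension one. The linearized operator has a threshold eigenvalue, which we control by sorting its eigenfunctions according to their vanishing moments, as in the work of Erdo\u{g}an, Green and LaMaster on wave operators. We also prove that it has no other embedded eigenvalues.
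\end{abstract}

\title[Ground states of the energy-critical Schr\"odinger equation]{Conditional asymptotic stability of the ground state for the energy-critical Schr\"odinger equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study the long time behavior of solutions to the focusing energy-critical Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p=\tfrac{n+2}{n-2},\quad u(0)\in\dot H^1(\R^n).
\end{equation}
The flow conserves the energy $E(u)=\int\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}$. It commutes with phase rotations, translations, and the scaling $h_\lambda=\lambda^{-k}h(\cdot/\lambda)$ with time rescaled by $\lambda^2$, where $k=\frac{n-2}2$. The ground state is the static solution
$$
W(x)=\Big(1+\frac{|x|^2}{n(n-2)}\Big)^{-k}.
$$
Let $d(u)$ be the distance in $\dot H^1$ from $u$ to the orbit $\{e^{i\theta}W_\lambda(\cdot-y)\}$. We call a solution with forward lifespan $[0,T_+)$ \emph{$\delta$-trapped} if $d(u(t))\leq\delta$ for all $0\leq t<T_+$.

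The ground state has one exponentially unstable direction, so the question of its asymptotic stability concerns the trapped solutions. Trapping puts no restriction on the scale. A trapped solution might concentrate in finite or infinite time, spread out, or oscillate forever. We show that none of this happens in high dimensions.

Throughout, $n\geq7$, $q=\frac{2n}{n-2}$, $q'=\frac{2n}{n+2}$ and $\la x\ra=(1+|x|^2)^{1/2}$. Constants implicit in $\les$ and $O(\cdot)$ depend only on $n$. We first state the result for even solutions, which include the radial ones.

\begin{theorem}\label{thm:even}
Let $n\geq 7$. There is $\delta>0$ such that every even $\delta$-trapped solution of \eqref{nls} has $T_+=\infty$ and satisfies
$$
\lim_{t\to\infty}\big\|u(t)-e^{i\theta_\infty}W_{\lambda_\infty}-e^{it\Delta}u_+\big\|_{\dot H^1}=0
$$
for some $\theta_\infty\in\R$, $\lambda_\infty\in(0,\infty)$ and $u_+\in\dot H^1$.
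\end{theorem}

Without symmetry the soliton can move. For $\sigma=(\theta,y,v)\in\R\times\R^n\times\R^n$ let
$$
G_\sigma h(x)=e^{i\theta+iv\cdot(x-y)}h(x-y).
$$

\begin{theorem}\label{thm:main}
Let $n\geq7$ and let $\delta>0$ be sufficiently small. Let $u$ be a $\delta$-trapped solution of \eqref{nls} with $\|u(0)-W\|_{\dot H^1}\leq\delta$. If $n=7$ or $8$, assume also that $u$ is even or that $\|u(0)\|_2\leq\delta^{-1}$. Then $T_+=\infty$, and $u=G_{\sigma}W_{\lambda}+\eta$ with $C^1$ functions $\sigma(t)$, $\lambda(t)$ such that:
\begin{enumerate}[i)]
\item $\|\nabla\eta\|_{L^\infty_tL^2_x\cap L^2_tL^q_x}+\sup_t(|\lambda-1|+|v|)\les\delta$;
\item $\|\eta(t)-e^{it\Delta}u_+\|_{\dot H^1}\to0$ as $t\to\infty$, for some $u_+\in\dot H^1$;
\item $\lambda$ and $v$ have limits $\lambda_\infty$ and $v_\infty$, and $\dot y\to2v_\infty$, $\dot\theta\to|v_\infty|^2$;
\item if $u$ is even, then $y=v=0$ and $\theta$ has a limit.
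\end{enumerate}
\end{theorem}

The condition on $u(0)-W$ is a normalization. It can be arranged by the symmetries, preserving evenness, after multiplying $\delta$ by a constant. Hence Theorem~\ref{thm:even} is a special case of Theorem~\ref{thm:main}.

We also determine which data are trapped. Let $Y_+$ be the unstable eigenfunction of the linearized equation and $\alpha_+$ its coefficient functional, see Section~\ref{sec:mfd}. Let $X=\dot H^1$ if $n\geq9$. If $n=7,8$, let $X$ be either $H^1$ or the even subspace of $\dot H^1$.

\begin{theorem}\label{thm:mfd}
Let $n\geq7$. For each sufficiently small $\delta>0$ there are $\eps_0>0$ and a continuous real function $a_*$ on $\{h\in X:\alpha_+(h)=0,\ \|h\|_X<\eps_0\}$, with $|a_*(h)|\leq2\|h\|_{\dot H^1}$, such that the following holds. For $|a|\leq2\eps_0$, the solution with data $W+h+aY_+$ is $\delta$-trapped if and only if $a=a_*(h)$. In that case it satisfies the conclusions of Theorem~\ref{thm:main}.
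\end{theorem}

We do not treat $n\leq6$, general $\dot H^1$ data when $n=7,8$, or the later behavior of solutions which leave the neighborhood of the orbit.

The dynamics of \eqref{nls} below the energy of $W$ were described by Kenig and Merle \cite{KM} for radial data and $n=3,4,5$. Killip and Visan \cite{KV} treated $n\geq5$, and Dodson \cite{Do} treated $n=4$, without symmetry. Radial solutions at the energy of $W$ were classified by Duyckaerts and Merle \cite{DM} and by Li and Zhang \cite{LZ}. Slightly above this energy, Nakanishi and Roy \cite{NR} showed that a radial solution in $\R^3$ scatters, blows up, or is trapped. To our knowledge, the asymptotic behavior of general trapped solutions with $E(u)>E(W)$ was not known in any dimension, even for radial data. Some restriction on $n$ is necessary. In $\R^3$, Ortoleva and Perelman \cite{OP} constructed solutions near the orbit whose scale tends to $0$ or $\infty$, and Schmid \cite{Sm} constructed solutions which concentrate in finite time.

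For the energy-critical heat equation, Collot, Merle and Rapha\"el \cite{CMR} classified the flow near $W$ when $n\geq7$. For the critical wave equation, Krieger, Nakanishi and Schlag \cite{KNS} constructed a center-stable manifold in the energy space. Conditional asymptotic stability for the cubic Schr\"odinger equation in $\R^3$ is due to Schlag \cite{Sc} and Beceanu \cite{B2}, and Li and Yang \cite{LY} recently excluded embedded eigenvalues for that problem by comparison arguments. There the zero modes lie in a spectral gap. For \eqref{nls} the gap closes, and they lie at the threshold of the continuous spectrum.

Our treatment of the threshold comes from the $L^p$ theory of wave operators. Erdo\u{g}an, Green and LaMaster \cite{EGL} isolate the effect of a zero energy eigenvalue in a finite rank term, and grade that term by the moments of $V\psi$, where $V$ is the potential and $\psi$ is an eigenfunction. If the moments of order less than $k_0$ vanish, the wave operators for $-\Delta+V$ are bounded on $L^r$ for $r<\frac n{2-k_0}$. See \cite{GG,Ya} for earlier results of this kind and \cite{CMY} for endpoints. These theorems do not apply here, since our operator is a non-selfadjoint matrix whose potential decays only like $|x|^{-4}$. We use the grading itself.

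In the energy space, the radiation is bounded in time with values in $L^{q}$, and square integrable in time with values in $L^{2n/(n-4)}$. The phase and scaling modes have $k_0=0$, and $q<\frac n2$ exactly when $n\geq7$. The translation modes have $k_0=1$, and $\frac{2n}{n-4}<n$ exactly when $n\geq7$. This makes the acceleration of the soliton integrable. Finally, one linear combination of the phase and scaling profiles gains a vanishing moment. This turns the worst quadratic terms in the equation for $\lambda$ into a time derivative.

Three further devices are borrowed. Localized orthogonality conditions, followed by a normal form correction, were used for Schr\"odinger maps by Gustafson, Nakanishi and Tsai \cite{GNT}. The comparison of Duhamel kernels for moving and fixed solitons is due to Beceanu \cite{B1}. Estimates which use the energy at both ends of a time interval appear in work of Metcalfe, Sterbenz and Tataru \cite{MST}.

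In Section~\ref{sec:prelim} we decompose the solution and reduce Theorem~\ref{thm:main} to a linear estimate, Proposition~\ref{prop:lin}, and a normal form, Proposition~\ref{prop:nf}. Section~\ref{sec:nf} proves the latter. Section~\ref{sec:M} contains the spectral analysis, from which we deduce Proposition~\ref{prop:lin} in Section~\ref{sec:lin}. Theorem~\ref{thm:mfd} is proved in Section~\ref{sec:mfd}.

\section{Preliminaries}\label{sec:prelim}

In this section we state the two main technical results and deduce Theorem~\ref{thm:main} from them. We begin with some known facts.

Let $\|F\|_{\cN}=\|\nabla F\|_{L^1_tL^2_x+L^2_tL^{q'}_x}$. The endpoint Strichartz estimate in Lorentz spaces \cite[Theorem 10.1]{KT} shows that solutions of $\partial_t\eta=i\Delta\eta+F$ satisfy
\begin{equation}\label{str}
\|\nabla\eta\|_{L^\infty_tL^2_x\cap L^2_tL^{q,2}_x}\les\|\eta(0)\|_{\dot H^1}+\|F\|_{\cN}.
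\end{equation}
By \cite{CW,TV}, equation \eqref{nls} has a unique maximal solution in $C([0,T_+);\dot H^1)$. On compact intervals it depends continuously on the data, and the norms on the left of \eqref{str} are finite. If they are finite on $[0,T_+)$, then $T_+=\infty$. The mass $\|u\|_2^2$ is conserved when it is finite.

We write $h=h_1+ih_2$, $(h,h')=\operatorname{Re}\int h\overline{h'}$ and $\Lambda=x\cdot\nabla+k$. The linearization at $W$ is the real-linear operator
$$
\cL h=i(\Delta h+f'(W)h)=L_-h_2-iL_+h_1,
$$
where $L_+=-\Delta-pW^{p-1}$ and $L_-=-\Delta-W^{p-1}$. On $\dot H^1$ the following holds, see \cite{BE}. The operator $L_-$ is nonnegative, with kernel spanned by $W$. The operator $L_+$ has Morse index one, is nonnegative on functions orthogonal to the radial ones, and has kernel spanned by $\Lambda W$ and the $\partial_jW$. Thus $\ker\cL$ is spanned by the $n+2$ entries of
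$$
\psi=(iW,-\Lambda W,-\partial_1W,\dots,-\partial_nW).
$$
We write $\cL_\lambda$ and $\psi^\lambda$ when $W$ is replaced by $W_\lambda$. With $\mu=\|W\|_2^2$, we have
\begin{equation}\label{alg}
(W,\Lambda W)=-\mu,\qquad L_-(x_jW)=-2\partial_jW,\qquad L_+W=-(p-1)W^p.
\end{equation}

Fix a nonzero radial cutoff $0\leq\chi\in C_c^\infty$. Let $\zeta_j$ be a multiple of $\chi\psi_j$, let $\varphi_j$ be a multiple of $i\chi\partial_jW$, and put
$$
\ell_j(h)=(h,\zeta_j),\qquad\omega_j(h)=(h,i\partial_jW).
$$
By parity, the multiples can be chosen so that
\begin{equation}\label{dual}
\begin{gathered}
\ell_j(\psi_l)=\delta_{jl},\qquad \ell_j(ix_lW)=0,\\
\omega_j(\psi_l)=0,\qquad \omega_j(ix_lW)=-\tfrac\mu2\delta_{jl},\qquad\omega_j(\varphi_l)=\delta_{jl}.
\end{gathered}
\end{equation}

The functions $W$ and $\Lambda W$ decay like $|x|^{2-n}$, since their Laplacians have nonzero integral. This moment vanishes for $\partial_jW$ and for $\Lambda W+kW$, which therefore decay faster. Explicitly,
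\begin{equation}\label{moment}
\nabla W=O(\la x\ra^{1-n}),\qquad\Psi:=\Lambda W+kW=2kW^{\frac n{n-2}}=O(\la x\ra^{-n}).
\end{equation}
Also $\nabla\Lambda W=O(\la x\ra^{1-n})$ and $\Lambda\Psi=O(\la x\ra^{-n})$. The next lemma measures the gain.

\begin{lemma}\label{lem:pair}
Suppose that $w\in L^q$ and $\||x|^{-2}w\|_2\les g$. For dyadic $R\geq1$ let $A_R=\int_{R/2\leq\la x\ra\leq2R}|w|\la x\ra^{2-n}$. Then $A_R\les\min(gR^{1/2},\|w\|_qR^{-1/2})$, and
\begin{align}
\int|w|\la x\ra^{1-n}&\les\min(g,\|w\|_q),\label{pair1}\\
\int|w|\la x\ra^{2-n}\leq\sum_RA_R&\les\min\big((g\|w\|_q)^{1/2},\|w\|_q\big).\label{pair0}
\end{align}
\end{lemma}

\begin{proof}
H\"older's inequality gives $A_R\les\min(gR^{4-n/2},\|w\|_qR^{3-n/2})$. Now use $n\geq7$, and sum $A_R/R$ and $A_R$ over $R$.
\end{proof}

\begin{lemma}\label{lem:dec}
If $d(u)$ is sufficiently small, then $u=G_\sigma(W_\lambda+w)$ with
\begin{equation}\label{orth}
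(w,\zeta_j(\cdot/\lambda))=0\quad(1\leq j\leq n+2),\qquad(w,i\partial_jW_\lambda)=0\quad(1\leq j\leq n),
\end{equation}
and $\eta:=G_\sigma w$ satisfies $\|\eta\|_{\dot H^1}+\lambda|v|\les d(u)$. The parameters are locally unique, continuous in $u$, and $C^1$ in time along solutions of \eqref{nls}. If $u$ is even, then $y=v=0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $\|u-W\|_{\dot H^1}\leq2d(u)$. With $w=G_\sigma^{-1}u-W_\lambda$, the expressions in \eqref{orth} are $C^1$ functions of $(\sigma,\lambda)$ and $u\in L^q$, because $\la x\ra\nabla W\in L^{q'}$. At $u=W$, $\sigma=0$, $\lambda=1$ their Jacobian in $(\sigma,\lambda)$ is invertible by \eqref{dual}. The implicit function theorem gives parameters with $|\sigma|+|\lambda-1|\les d(u)$. The bound for $\eta$ follows since $W$ and $|x|\nabla W$ lie in $L^2$. Differentiability in time follows from $u_t\in C(\dot H^{-1})$. If $u$ is even, then $|y|/\lambda\les d(u)$. Reflection replaces $(y,v)$ by $(-y,-v)$, so local uniqueness gives the last claim.
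\end{proof}

We apply this to a $\delta$-trapped solution. Define
$$
\beta=\dot\theta-v\cdot\dot y+|v|^2,\qquad\nu=\dot\lambda/\lambda,\qquad\gamma=\dot y-2v,\qquad m=(\beta,\nu,\gamma),
$$
and $N=f(W_\lambda+w)-f(W_\lambda)-f'(W_\lambda)w$. With the skew-symmetric operator $D=i\beta-\gamma\cdot\nabla+i\dot v\cdot x$, we have $(\partial_t-i\Delta)G_\sigma=G_\sigma(\partial_t-i\Delta+D)$. Therefore
\begin{equation}\label{eta}
\partial_t\eta-i\Delta\eta=G_\sigma\big[if'(W_\lambda)w+iN-m\cdot\psi^\lambda-i\dot v\cdot xW_\lambda\big].
\end{equation}
For a test function $\Xi(t)$ this gives
\begin{equation}\label{test}
\frac d{dt}(w,\Xi)=(w,(\partial_t+D)\Xi)+(w,\cL_\lambda^*\Xi)+(iN-m\cdot\psi^\lambda-i\dot v\cdot xW_\lambda,\Xi).
\end{equation}
Since $(w,\Xi)=(\eta,G_\sigma\Xi)$, we may use \eqref{test} for the smooth $\Xi$ below whenever $G_\sigma\Xi$ is $C^1$ in time with values in $L^{q'}$. If $u$ has finite mass, $L^{q'}$ may be replaced by $L^2$. Note that $\cL_\lambda^*\Xi=0$ for $\Xi=W_\lambda$, $i\Lambda W_\lambda$ and $i\partial_jW_\lambda$.

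From now on let
$$
g(t)=\|\nabla\eta(t)\|_{L^{q,2}},\qquad g_*=\min(g,\|\eta\|_q),\qquad\kappa=\tfrac1{n-2}.
$$
Let $\cX^s$ be the Hilbert space with norm $(\|\la x\ra^sh\|_2^2+\|\la x\ra^s\nabla h\|_2^2)^{1/2}$. For $|v|\leq1$, the Sobolev and H\"older inequalities in Lorentz spaces give
\begin{equation}\label{emb}
\|w\|_{\frac{2n}{n-4}}+\||x|^{-2}w\|_2+\|w\|_{\cX^{-9/4}}\les g,\qquad\|\nabla G_\sigma F\|_{q'}\les\|F\|_{\cX^{5/4}}.
\end{equation}

\begin{lemma}\label{lem:mod}
Let $\varrho$ and $\delta$ be sufficiently small. At any time when $d(u)\leq\delta$ and $|\lambda-1|\leq\varrho$, we have
\begin{gather}
\|N\|_2+\|\nabla G_\sigma N\|_{q'}\les\delta^\kappa g,\qquad\|N\|_{q'}\les\|\eta\|_q^p,\qquad\int|N|W\les g^2,\label{N}\\
|m|\les g_*,\qquad|\dot v|\les\min(g^2,\delta^\kappa g_*),\qquad|m_j-\ell_j(\cL w)|\les(\varrho+\delta^\kappa)g.\label{m}
\end{gather}
\end{lemma}

\begin{proof}
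Since $1<p<2$, we have $|N|\les\min(|w|^p,W^{p-2}|w|^2)$. Together with $W^{p-1}\les|x|^{-4}$ and \eqref{emb}, this gives the last two bounds in \eqref{N}. Let $S=G_\sigma W_\lambda$, so that $|\nabla S|\les|S|$. Then
$$
\nabla G_\sigma N=[f'(S+\eta)-f'(S)]\nabla\eta+[f'(S+\eta)-f'(S)-f''(S)\eta]\nabla S.
$$
The first term is $O(|\eta|^{p-1}|\nabla\eta|)$, so its $L^{q'}$ norm is $O(\delta^{p-1}g)$. The second is bounded by a multiple of
$$
|S|^{p-1}|\eta|\min(1,|\eta|/|S|)\les\la x-y\ra^{-3}|\eta|^{1+\kappa}.
$$
Its $L^{q'}$ norm is $\les\|\la x\ra^{-3}\|_{2n/5}\|\eta\|_q^\kappa\|\eta\|_{2n/(n-4)}\les\delta^\kappa g$. The bound for $\|N\|_2$ follows by Sobolev embedding.

By \eqref{N}, the pairing of $N$ with a fixed function in $L^2\cap L^q$ is $O(\delta^\kappa g_*)$. We now differentiate \eqref{orth}. Taking $\Xi=\zeta_j(\cdot/\lambda)$ in \eqref{test} gives
$$
|m_j-\ell_j(\cL w)|\les(\varrho+\delta^\kappa)(g_*+|m|)+|\dot v|,\qquad|\ell_j(\cL w)|\les g_*.
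$$
For $\Xi=i\partial_jW_\lambda$ we have $\cL_\lambda^*\Xi=0$ and $(\psi^\lambda,\Xi)=0$. Moreover, by \eqref{moment},
$$
|(\partial_t+D)\Xi|\les|m|\la x\ra^{1-n}+|\dot v|\la x\ra^{2-n}.
$$
Lemma~\ref{lem:pair} and \eqref{dual} then give $|\dot v|\les|m|g_*+\delta|\dot v|+\min(g^2,\delta^\kappa g_*)$. Absorbing the small terms proves \eqref{m}.
\end{proof}

We remove the threshold singularity by a finite rank correction of the potential. Let $Ph=\sum\ell_j(h)\psi_j$, $P'h=\sum\omega_j(h)\varphi_j$, and
\begin{equation}\label{B}
\cB h=if'(W)h-P\cL h-Ph-P'h.
\end{equation}
Since $n\geq7$, we have $\psi_j\in\cX^{5/4}$ and $\la x\ra^{9/4}\nabla W\in L^2$. Hence $\cB:\cX^{-9/4}\to\cX^{5/4}$ is bounded. Our two main technical results are the following.

\begin{prop}\label{prop:lin}
There is $\delta_1>0$ with the following property. Let $\sigma$ be a $C^1$ path on $[0,T]$ with $|v|+|\beta|+|\gamma|+|\dot v|\leq\delta_1$. Suppose that $\eta\in C([0,T];\dot H^1)$, $\nabla\eta\in L^2_tL_x^{q,2}$, and
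$$
\partial_t\eta=i\Delta\eta+G_\sigma\cB G_\sigma^{-1}\eta+F.
$$
Then, uniformly in $T$,
$$
\|\nabla\eta\|_{L^2([0,T];L^{q,2})}\les\|\eta(0)\|_{\dot H^1}+\|\eta(T)\|_{\dot H^1}+\|F\|_{\cN}.
$$
\end{prop}

\begin{prop}\label{prop:nf}
Assume the hypotheses of Theorem~\ref{thm:main}. On any interval where $|\lambda-1|\leq\varrho$ there is a locally absolutely continuous function $\Pi_1$ with
$$
|\Pi_1|\les\|\eta\|_q,\qquad\Big|\frac d{dt}(\log\lambda+\Pi_1)\Big|\les\delta^{-1}g^2.
$$
If $u$ is even, the same holds with $\theta$ in place of $\log\lambda$ and another function $\Pi_2$ in place of $\Pi_1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We fix a small $\varrho$ and take $\delta\ll\varrho$. Initially $|\lambda(0)-1|\les\delta$. Suppose that $|\lambda-1|\leq\varrho$ on $[0,T]\subset[0,T_+)$, and let $\Gamma(T)=\|g\|_{L^2(0,T)}$. The right side of \eqref{eta} equals $G_\sigma\cB w+G_\sigma[F_0+iN-i\dot v\cdot xW_\lambda]$, where
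$$
F_0=i\big(f'(W_\lambda)-f'(W)\big)w+(P\cL w-m\cdot\psi^\lambda)+Pw+P'w.
$$
By \eqref{orth} and \eqref{pair1}, $|\ell_j(w)|+|\omega_j(w)|\les\varrho g$. With \eqref{m} this gives $\|F_0\|_{\cX^{5/4}}\les(\varrho+\delta^\kappa)g$. Since $xW\in H^1$, the term containing $\dot v$ is $O(\Gamma^2)$ in $L^1_t\dot H^1$. Proposition~\ref{prop:lin}, \eqref{emb} and \eqref{N} yield
$$
\Gamma\les\delta+(\varrho+\delta^\kappa)\Gamma+\Gamma^2.
$$
The same holds on every shorter interval $[0,T']$, and $\Gamma$ is continuous with $\Gamma(0)=0$. Hence $\Gamma(T)\les\delta$. Proposition~\ref{prop:nf} now improves the assumed bound to $|\lambda-1|\les\delta$. By continuity both estimates hold on all of $[0,T_+)$.

If $T_+$ were finite, then $\nabla u$ would belong to $L^\infty_tL^2_x\cap L^2_tL^{q,2}_x$ on $[0,T_+)$, which is impossible. So $T_+=\infty$ and i) holds. The right side of \eqref{eta} has finite $\cN$ norm on $[0,\infty)$, which gives ii). In particular $\|\eta(t)\|_q\to0$. By \eqref{m}, $m\to0$ and $\dot v\in L^1$. These facts, Proposition~\ref{prop:nf} and Lemma~\ref{lem:dec} give iii) and iv).
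\end{proof}

\section{Proof of Proposition~\ref{prop:nf}}\label{sec:nf}

In this section we treat the two modes which have no vanishing moment. We write $\cE$ for any quantity that is $O(\delta^{-1}g^2)$. Let
$$
z_1=\frac{(w,W_\lambda)}{\mu\lambda^2},\qquad z_2=\frac{(w,i\Lambda W_\lambda)}{\mu\lambda^2}.
$$
By \eqref{pair0}, $|z|\les\|\eta\|_q$ and $|z|^2\les\delta g$. We do not know that terms of size $|m||z|$ are integrable in time, but by \eqref{m} we have
\begin{equation}\label{cubic}
|m||z|^2\les\delta g^2.
\end{equation}

\begin{lemma}\label{lem:z}
Under the hypotheses of Proposition~\ref{prop:nf},
\begin{align}
\dot z_1&=-\nu+(k-2)\nu z_1-k^{-1}\beta z_2+\cE,\label{z1}\\
\dot z_2&=\beta+k\beta z_1+(k-2)\nu z_2+\cE.\label{z2}
\end{align}
\end{lemma}

\begin{proof}
We use \eqref{test} with $\Xi=W_\lambda$ and $\Xi=i\Lambda W_\lambda$. First we claim that
$$
|\dot v|\int|w||x|W=\cE,
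$$
the term being absent if $u$ is even. If $n\geq9$, this follows from \eqref{m} and $|x|W\in L^{q'}$. In the remaining case $\|w\|_2\les\delta^{-1}$ by conservation of mass, and $|x|W\in L^2$. The same observations justify the use of \eqref{test}. This is the only place where the additional hypothesis for $n=7,8$ is used.

The terms containing $N$ are $O(g^2)$ by \eqref{N}. The terms $(w,\gamma\cdot\nabla\Xi)$ are $O(g^2)$ by \eqref{pair1}. Using \eqref{alg} and parity, we are left with
\begin{align*}
\frac d{dt}(w,W_\lambda)&=-\mu\lambda^2\nu-\nu(w,\Lambda W_\lambda)+\beta(w,iW_\lambda)+\cE,\\
\frac d{dt}(w,i\Lambda W_\lambda)&=\mu\lambda^2\beta-\beta(w,\Lambda W_\lambda)-\nu(w,i\Lambda^2W_\lambda)+\cE.
\end{align*}
Now we use the cancellation \eqref{moment}. By \eqref{pair1}, pairings of $w$ with $\Psi_\lambda$ and $\Lambda\Psi_\lambda$ are $O(g)$. Hence, up to errors $O(g)$,
$$
(w,\Lambda W_\lambda)=-k\mu\lambda^2z_1,\qquad(w,iW_\lambda)=-k^{-1}\mu\lambda^2z_2,\qquad(w,i\Lambda^2W_\lambda)=-k\mu\lambda^2z_2.
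$$
These errors are multiplied by $m=O(g)$. Differentiating the factor $\lambda^{-2}$ in $z_j$ contributes $-2\nu z_j$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nf}]
Multiplying \eqref{z1} and \eqref{z2} by $z_j$ and using \eqref{cubic}, we find
$$
\nu z_j=-\dot z_1z_j+\cE,\qquad\beta z_j=\dot z_2z_j+\cE.
$$
Substituting these back gives
\begin{gather}
\frac d{dt}\Big(\log\lambda+z_1+\frac{k-2}2z_1^2+\frac1{2k}z_2^2\Big)=\cE,\nonumber\\
\beta=\frac d{dt}\big(z_2+(k-2)z_1z_2\big)-(2k-2)z_1\dot z_2+\cE.\label{beta}
\end{gather}
The first identity proves the claim for $\lambda$.

Let $u$ be even, so that $\beta=\dot\theta$ and $D=i\beta$. It remains to treat $z_1\dot z_2$. Take a smooth dyadic partition of unity $1=\sum_{R\geq1}\chi_R$, with $\chi_R$ supported in $R/2\leq\la x\ra\leq2R$. Inserting it in the definition of $z_j$ gives $z_j=\sum_Rz_{j,R}$, with $|z_{j,R}|\les A_R$.

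The bracket in \eqref{eta} is $O(g)$ in $L^2$, and $\|\chi_RW\|_2\les R^{-3/2}$. In $\dot z_{j,R}$ the Laplacian contributes $O(R^{-2}A_R)$, while $D$ and the time derivative of the test function contribute $O(|m|A_R)$. By Lemma~\ref{lem:pair},
$$
|z_{j,R}|\les A_R\les gR^{1/2},\qquad|\dot z_{j,R}|\les gR^{-3/2}+gA_R.
$$
Let $\Pi=\sum_{R>R'}z_{1,R}z_{2,R'}$, so that $|\Pi|\les\|\eta\|_q^2$. Since also $A_R\les\delta R^{-1/2}$, the differentiated series converge in $L^1_{loc}$, and
$$
z_1\dot z_2-\dot\Pi=\sum_{R\leq R'}z_{1,R}\dot z_{2,R'}-\sum_{R>R'}\dot z_{1,R}z_{2,R'}.
$$
In both sums the derivative falls on the larger scale. By \eqref{pair0} they are bounded by a multiple of
$$
g^2\sum_{R\leq R'}R^{1/2}(R')^{-3/2}+g\Big(\sum_RA_R\Big)^2\les g^2.
$$
Together with \eqref{beta}, this proves the claim for $\theta$.
\end{proof}

\section{The resolvent and the invertibility of $M(\tau)$}\label{sec:M}

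In this section we show that $i\Delta+\cB$ has no eigenvalues or resonances on the imaginary axis. We start with the free evolution.

\begin{lemma}\label{lem:free}
If the velocities in $\sigma$ and $\sigma'$ have length at most one, then
$$
\|G_\sigma^{-1}e^{it\Delta}G_{\sigma'}\|_{\cX^{5/4}\to\cX^{-5/4}}\les\la t\ra^{-9/8}.
$$
For $t>0$, the operator $e^{it\Delta}:\cX^{5/4}\to\cX^{-5/4}$ is compact and norm continuous in $t$.
\end{lemma}

\begin{proof}
The operators $G_\sigma^{\pm1}$ are uniformly bounded on each $W^{1,r}$. For $|t|\leq1$ we use $H^1$. For $|t|\geq1$, choose $r$ with $n(\frac12-\frac1r)=\frac98$. Then $\cX^{5/4}\subset W^{1,r'}$ and $W^{1,r}\subset\cX^{-5/4}$, and the $L^{r'}\to L^r$ dispersive estimate gives the bound.

With compactly supported weights on both sides, $e^{it\Delta}$ is Hilbert--Schmidt on $L^2$ and norm continuous for $t>0$. Such operators approximate $\la x\ra^{-5/4}e^{it\Delta}\la x\ra^{-5/4}$ in norm, uniformly in $t$. Since $e^{it\Delta}$ commutes with $\nabla$, the last claim follows.
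\end{proof}

For the rest of this section we identify $h$ with $(h_1,h_2)$ and complexify. The original multiplication by $i$ becomes $J(h_1,h_2)=(-h_2,h_1)$, and $i$ denotes the new imaginary unit. Then $\cL=J(\Delta+V)$ with $V=\operatorname{diag}(pW^{p-1},W^{p-1})$. For $\tau\in\R$ define
$$
\mathcal R(\tau)=\int_0^\infty e^{-i\tau t}e^{tJ\Delta}\,dt=(i\tau+0-J\Delta)^{-1},\qquad M(\tau)=I-\mathcal R(\tau)\cB.
$$
By Lemma~\ref{lem:free} and the Riemann--Lebesgue lemma, $\mathcal R(\tau):\cX^{5/4}\to\cX^{-5/4}$ is compact, is norm continuous in $\tau$, and tends to zero as $|\tau|\to\infty$.

\begin{prop}\label{prop:M}
The operators $M(\tau)$, $\tau\in\R$, are invertible on $\cX^{-9/4}$, with uniformly bounded inverses.
\end{prop}

The main step is to exclude nonzero embedded eigenvalues. As in \cite{LY}, we separate variables and use comparison arguments.

\begin{lemma}\label{lem:embedded}
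If $\tau>0$, $\Phi\in H^2(\R^n;\C^2)$ and $\cL\Phi=i\tau\Phi$, then $\Phi=0$.
\end{lemma}

\begin{proof}
With $a=\Phi_1$ and $b=i\Phi_2$, the equation is
\begin{equation}\label{ab}
L_+a=-\tau b,\qquad L_-b=-\tau a.
\end{equation}
Suppose that $\Phi\neq0$. Taking real or imaginary parts and projecting onto a real spherical harmonic of degree $l$, we obtain a nonzero real solution. We denote its radial profiles again by $a(r),b(r)$.

The functions $Z_\pm=r^{\frac{n-1}2}(a\pm b)$ satisfy $Z_\pm''=\pm\tau Z_\pm$, up to linear terms with coefficients $O(r^{-2})$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, this system has a basis of solutions asymptotic to the unperturbed ones, with exponents $\pm\sqrt\tau$ and $\pm i\sqrt\tau$. Since $Z_\pm\in L^2(dr)$, we may normalize so that
$$
(Z_+,Z_-)=e^{-\sqrt\tau r}\big((1,0)+o(1)\big).
$$
Thus $a$ and $b$ are both positive for large $r$, and they decay exponentially together with their derivatives.

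First let $l\geq1$. Let $(r_0,\infty)$, $r_0\geq0$, be the largest interval of this form on which $a,b>0$. If $r_0=0$ or $b(r_0)=0$, the quadratic form of $L_-$ on the restriction of $b$ to $r>r_0$ equals
$$
-\tau\int_{r_0}^\infty ab\,r^{n-1}dr<0.
$$
Otherwise $a(r_0)=0$, and the same holds for $L_+$ and $a$. Both forms are nonnegative in degree $l\geq1$, a contradiction.

Now let $l=0$, and set
$$
I(r)=\int_r^\infty aW\,s^{n-1}ds.
$$
Integrating the second equation in \eqref{ab} against $W$ over $(r,\infty)$ gives
\begin{equation}\label{flux}
r^{n-1}W^2(b/W)'=-\tau I(r).
\end{equation}
In particular $I(0)=0$. Since $I>0$ for large $r$, it has a largest zero $r_0\geq0$, and necessarily $a(r_0)\leq0$. By \eqref{flux}, $b/W$ decreases to zero on $(r_0,\infty)$. Hence $b>0$ there.

For $\phi$ in the span of $W$ and $\Lambda W$, the first equation in \eqref{ab} and Green's formula give
\begin{equation}\label{green}
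-\tau\int_r^\infty b\phi\,s^{n-1}ds=\int_r^\infty aL_+\phi\,s^{n-1}ds+r^{n-1}(\phi a'-a\phi')(r).
\end{equation}
With $r_*^2=n(n-2)$, the quotient
$$
\frac{\Lambda W}W=k\,\frac{r_*^2-r^2}{r_*^2+r^2}
$$
is strictly decreasing. Let $r_1\geq r_0$ be the largest zero of $a$, so that $a'(r_1)\geq0$. If $r_1\geq r_*$, take $\phi=-\Lambda W$ and $r=r_1$ in \eqref{green}. The left side is negative and the right side is nonnegative. Therefore $r_0\leq r_1<r_*$, and $c:=\Lambda W(r_0)/W(r_0)>0$.

Finally take $\phi=cW-\Lambda W$ and $r=r_0$. Then $\phi(r_0)=0$, $\phi'(r_0)\geq0$, and $\phi>0$ on $(r_0,\infty)$. The left side of \eqref{green} is negative, and the boundary term is nonnegative. By \eqref{alg}, $L_+\phi=-c(p-1)W^p$. Since $I(r_0)=0$, an integration by parts gives
$$
\int_{r_0}^\infty aL_+\phi\,s^{n-1}ds=c(p-1)\int_{r_0}^\infty I'W^{p-1}ds=-c(p-1)\int_{r_0}^\infty I\,(W^{p-1})'ds>0.
$$
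This contradicts \eqref{green}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:M}]
By the Fredholm alternative and the properties of $\mathcal R(\tau)$, it suffices to prove injectivity. By complex conjugation we may take $\tau\geq0$. Let $h\in\cX^{-9/4}$ satisfy $h=\mathcal R(\tau)\cB h$. Then
$$
i\tau h=\cL h-P\cL h-Ph-P'h.
$$
We may apply $\omega_j$ to this equation and integrate by parts, since $\partial_jW$ and its derivatives lie in $\la x\ra^{-9/4}L^2$. Using $\omega_j(\cL h)=0$ and \eqref{dual}, we get $(1+i\tau)\omega_j(h)=0$. Applying $\ell_j$ then gives $(1+i\tau)\ell_j(h)=0$. Thus, with $\psi_h=P\cL h\in\ker\cL$,
\begin{equation}\label{h}
Ph=P'h=0,\qquad h=\mathcal R(\tau)(JVh-\psi_h).
\end{equation}

Suppose that $\tau=0$. Then $h\in\dot H^1$, since $\cX^{5/4}\subset L^{q'}\subset\dot H^{-1}$. The equation $\cL h=\psi_h$ has the form
$$
L_+h_1=c_1W,\qquad L_-h_2=c_2\Lambda W+c'\cdot\nabla W.
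$$
Pairing with $\Lambda W$ and $W$ respectively, we get $c_1=c_2=0$ from \eqref{alg}. Hence $h$ lies in the span of the $\psi_j$ and the vectors $(0,x_jW)$. By \eqref{dual} and \eqref{h}, $h=0$.

Suppose that $\tau>0$. Integrating the time derivative of $e^{-i\tau t}e^{tJ\Delta}\psi_h$ gives $\psi_h=\mathcal R(\tau)(i\tau\psi_h+JV\psi_h)$. Therefore $\Phi=h+\psi_h/(i\tau)$ satisfies $\Phi=\mathcal R(\tau)JV\Phi$. In the components $\Phi_\pm=\Phi_1\pm i\Phi_2$ and $F_\pm=(V\Phi)_\pm\in\cX^{5/4}$, this reads
$$
\Phi_+=(-\Delta+\tau)^{-1}F_+,\qquad\Phi_-=(-\Delta-\tau+i0)^{-1}F_-.
$$
The sum $\int\Phi_+\overline{F_+}+\int\Phi_-\overline{F_-}$ is real, because $V$ is real and symmetric. Its first term is real, so its second term is real too. Consequently $\widehat{F_-}$ vanishes on the sphere $|\xi|^2=\tau$.

Agmon's theorem \cite[Theorem 3.2]{Ag} states that if $\la x\ra^sF\in L^2$, $s>\frac12$, and $\widehat F$ vanishes on this sphere, then $\la x\ra^{s-1}(-\Delta-\tau\pm i0)^{-1}F\in L^2$. With $s=\frac54$ we obtain $\Phi\in L^2$, and then $\Phi\in H^2$. By Lemma~\ref{lem:embedded}, $\Phi=0$. Thus $h\in\ker\cL$, and $h=Ph=0$.
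\end{proof}

\section{Proof of Proposition~\ref{prop:lin}}\label{sec:lin}

In this section we deduce the estimate for a moving soliton from Proposition~\ref{prop:M}. Extend $\sigma$ continuously to $\R$ by requiring $\beta=\gamma=\dot v=0$ outside $[0,T]$. Extend $\eta$ and $F$ by zero, and let $w=G_\sigma^{-1}\eta$. By \eqref{emb}, $w\in L^2(\R;\cX^{-9/4})$. Duhamel's formula gives, for all $t\in\R$,
\begin{equation}\label{duh}
\eta(t)=\eta^0(t)+\int_{-\infty}^te^{i(t-s)\Delta}G_{\sigma(s)}\cB w(s)\,ds,
\end{equation}
where
$$
\eta^0(t)=\mathbf 1_{t\geq0}\,e^{it\Delta}\eta(0)-\mathbf 1_{t>T}\,e^{i(t-T)\Delta}\eta(T)+\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds.
$$
Let $\Theta=\|\eta(0)\|_{\dot H^1}+\|\eta(T)\|_{\dot H^1}+\|F\|_{\cN}$. By \eqref{str} and \eqref{emb},
$$
\|G_\sigma^{-1}\eta^0\|_{L^2(\R;\cX^{-9/4})}\les\Theta.
$$
We write \eqref{duh} as $(I-\cK_\sigma\cB)w=G_\sigma^{-1}\eta^0$, where $\cK_\sigma$ has the operator-valued kernel
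$$
K_\sigma(t,s)=\mathbf 1_{t>s}\,G_{\sigma(t)}^{-1}e^{i(t-s)\Delta}G_{\sigma(s)}.
$$

When $\sigma=0$, the operator $I-\cK_0\cB$ is the Fourier multiplier $M(\tau)$ in time. It is invertible on $L^2(\R;\cX^{-9/4})$ by Proposition~\ref{prop:M} and Plancherel's theorem. We do not need its inverse to be causal, so the unstable eigenvalue plays no role. We claim that
\begin{equation}\label{close}
\|\cK_\sigma-\cK_0\|_{L^2(\R;\cX^{5/4})\to L^2(\R;\cX^{-9/4})}\to0\quad\text{as }\delta_1\to0,
\end{equation}
uniformly in the path.

Let $r=t-s>0$. By Galilean invariance, $e^{ir\Delta}G_{\sigma(s)}=G_{\sigma^*}e^{ir\Delta}$ with
$$
\sigma^*=\big(\theta(s)+r|v(s)|^2,\ y(s)+2rv(s),\ v(s)\big).
$$
Since $\dot y=2v+\gamma$ and $\dot\theta=|v|^2+\beta+v\cdot\gamma$, we have $|\sigma(t)-\sigma^*|\les\delta_1\la r\ra^2$. It follows that
$$
K_\sigma(t,s)=G_{\sigma'}e^{ir\Delta}\qquad\text{for some }\sigma'\text{ with }|\sigma'|\les\delta_1\la r\ra^2.
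$$
As $\sigma'\to0$, $G_{\sigma'}\to I$ strongly on $\cX^{-9/4}$. Since $e^{ir\Delta}$ is compact, the quantity
$$
e(r)=\sup_{\sigma,s}\|K_\sigma(s+r,s)-e^{ir\Delta}\|_{\cX^{5/4}\to\cX^{-9/4}}
$$
tends to zero with $\delta_1$ for each $r>0$. By Lemma~\ref{lem: free}, $e(r)\les\la r\ra^{-9/8}$. Dominated convergence and Young's inequality prove \eqref{close}.

For small $\delta_1$ we conclude that $\|w\|_{L^2(\R;\cX^{-9/4})}\les\Theta$. Then $\|G_\sigma\cB w\|_{\cN}\les\Theta$ by \eqref{emb}, and \eqref{str} finishes the proof.\qed

\section{Proof of Theorem~\ref{thm:mfd}}\label{sec:mfd}

In this section we use shooting and invariant cone arguments of a standard type, compare \cite{KNS}. Differences of solutions are measured in $L^2$, because $f'$ is only H\"older continuous.

By \cite{DM,LZ}, there are $e_0>0$ and nonzero radial Schwartz functions $Y_+$ and $Y_-=\overline{Y_+}$ with $\cL Y_\pm=\pm e_0Y_\pm$. The Hessian of $E$ at $W$ is
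$$
Q(h,h')=(L_+h_1,h_1')+(L_-h_2,h_2').
$$
It has Morse index one, and $Q(\cL h,h')=-Q(h,\cL h')$. Hence $Q(Y_\pm,Y_\pm)=0$ and $Q(Y_+,Y_-)=-2(L_-\operatorname{Im}Y_+,\operatorname{Im}Y_+)<0$. Define
$$
\alpha_\pm(h)=Q(h,Y_\mp)/Q(Y_+,Y_-).
$$
These are pairings with radial Schwartz functions. They vanish on $\psi_j$ and $ix_jW$, and they satisfy $\alpha_\pm(Y_\pm)=1$ and $\alpha_\pm\circ\cL=\pm e_0\alpha_\pm$.

\begin{lemma}\label{lem:hyp}
There are $c,C>0$ such that
\begin{equation}\label{coer}
Q(h,h)\geq c\|h\|_{\dot H^1}^2-C\Big(\alpha_+(h)^2+\alpha_-(h)^2+\sum_j\ell_j(h)^2\Big).
\end{equation}
Moreover, the norm of $e^{t\cL}$ on $L^2\cap\ker\alpha_+$ is $o(e^{e_0t})$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The span of $Y_\pm$ contains a negative direction for $Q$. So $Q\geq0$ on its $Q$-orthogonal complement $\{\alpha_+=\alpha_-=0\}$, where it vanishes only on $\ker\cL$. Since $Q$ is a compact perturbation of the $\dot H^1$ inner product, \eqref{coer} follows.

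The Hermitian extension of $Q$ vanishes identically on the span of the eigenfunctions of $\cL$ whose eigenvalues have positive real part. This span meets $\ker\cL$ trivially. As $Q$ has index one, it is therefore $\C Y_+$. By Duhamel's formula and local smoothing, $e^{t\cL}-e^{it\Delta}$ is compact on $L^2$. Thus the spectrum of $e^{\cL}$ outside the closed unit disk consists of eigenvalues of finite multiplicity, which come from eigenvalues of $\cL$. Since $\alpha_+(Y_+)\neq0$, the spectral radius of $e^{\cL}$ on $\ker\alpha_+$ is at most one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mfd}]
\emph{Existence.} While $d(u(t))$ is small, use Lemma~\ref{lem:dec} to define $a_\pm(t)=\alpha_\pm(w_{1/\lambda})$. We have
\begin{equation}\label{apm}
\lambda^2\dot a_\pm=\pm e_0a_\pm+O(d(u)^p),\qquad d(u)^2\les|E(u)-E(W)|+a_+^2+a_-^2.
\end{equation}
To see this at a given time, we may assume by symmetry that $\lambda=1$ and $\theta=y=0$. The first relation then follows from \eqref{test} and Lemma~\ref{lem:mod}. For the second, note that $\tilde w=u-W=e^{iv\cdot x}(W+w)-W$ has norm comparable to $d(u)$. It satisfies $\alpha_\pm(\tilde w)=a_\pm+O(d(u)^2)$ and $\ell_j(\tilde w)=O(d(u)^2)$. Now expand the $C^2$ functional $E$ at $W$ and use \eqref{coer}.

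Set $a_*(0)=0$, and let $\eps=\|h\|_{\dot H^1}>0$ and $|a|\leq2\eps$. For the data $W+h+aY_+$ we have
$$
a_+(0)=a+O(\eps^2),\qquad a_-(0)=O(\eps),\qquad E(u)-E(W)=O(\eps^2).
$$
Consider an initial time interval on which $|a_+|<3\eps$ and $d(u)$ is less than a fixed small constant. By \eqref{apm}, $|a_-|$ decreases whenever it exceeds $\eps$. Hence $|a_-|+d(u)\les\eps$, and by continuity this persists as long as $|a_+|<3\eps$. Again by \eqref{apm}, $|a_+|$ strictly increases on such an interval whenever $|a_+|\geq\eps$.

Let $\mathcal O_\pm$ be the set of $a\in[-2\eps,2\eps]$ for which there is $t<T_+$ with $\pm a_+(t)>\eps$ and $|a_+|<3\eps$ on $[0,t]$. These sets are disjoint and contain $\pm2\eps$ respectively. They are relatively open by continuous dependence. Hence some $a=a_*(h)$ belongs to neither. The corresponding solution has $|a_+|\leq\eps$ and $d(u)\les\eps$ on $[0,T_+)$. For small $\eps_0$ it is $\delta$-trapped and satisfies the hypotheses of Theorem~\ref{thm:main}.

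\emph{Uniqueness.} By Lemma~\ref{lem:hyp}, fix $t_0$ such that $e^{e_0t_0}\geq4$ and the norm of $e^{t_0\cL}$ on $L^2\cap\ker\alpha_+$ is at most $e^{e_0t_0}/10$. We take $\delta\ll\varsigma\ll1$ and write $o(1)$ for quantities which tend to zero with $\varsigma$.

Suppose that $u$ and $\tilde u$ are $\delta$-trapped solutions with the same $h$ and different $a$. Theorem~\ref{thm:main} applies to both. Their difference $U=u-\tilde u$ has $U(0)\in L^2$ and solves
$$
\partial_tU=i\Delta U+i\mathcal VU,\qquad\mathcal V=\int_0^1f'(\tilde u+sU)\,ds.
$$
Since $\mathcal VU\in L^\infty_tL^{q'}_x$, Strichartz estimates give $U\in C([0,\infty);L^2)$. Let $G_j=G_{(\theta(jt_0),y(jt_0),0)}$, with the parameters of $u$, and let $U_j=G_j^{-1}U(jt_0)$. Suppose that
\begin{equation}\label{cone}
\|U_j\|_2\leq\varsigma,\qquad\|U_j\|_2\leq2\|Y_+\|_2|\alpha_+(U_j)|.
\end{equation}
This holds for $j=0$.

At time $jt_0$, the solitons of $u$ and $\tilde u$ differ by $O(\varsigma)$ in $L^2+L^q$. Their scales are $1+O(\delta)$ and their velocities are $O(\delta)$. So their centers, and their phases modulo $2\pi$, differ by $O(\varsigma)$. As $\alpha_+$ annihilates $\ker\cL$, it follows that
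\begin{equation}\label{upper}
|\alpha_+(U_j)|\les\delta+\varsigma^2.
\end{equation}
By \eqref{m}, phases and centers move with speed $O(\delta)$. Hence $G_j^{-1}u$ and $G_j^{-1}\tilde u$ both equal $W+o(1)$ in $L^q$ on $[jt_0,(j+1)t_0]$. On this interval $G_j^{-1}\mathcal VG_j=f'(W)+o(1)$ in $L^\infty_tL^{n/2}_x$. The group $e^{t\cL}$ satisfies the $L^2$ Strichartz estimates on $[0,t_0]$, because its potential is bounded. Therefore
$$
\|G_j^{-1}U((j+1)t_0)-e^{t_0\cL}U_j\|_2=o(1)\|U_j\|_2.
$$
The operator $G_{j+1}^{-1}G_j$ is unitary on $L^2$, and composing with it changes the functional $\alpha_+$ by $o(1)$ in norm. Since $\|U_j-\alpha_+(U_j)Y_+\|_2\leq3\|Y_+\|_2|\alpha_+(U_j)|$, we obtain
\begin{align*}
|\alpha_+(U_{j+1})|&=(1+o(1))\,e^{e_0t_0}|\alpha_+(U_j)|,\\
\|U_{j+1}\|_2&\leq\big(\tfrac{13}{10}+o(1)\big)e^{e_0t_0}\|Y_+\|_2|\alpha_+(U_j)|.
\end{align*}
Thus the second inequality in \eqref{cone} passes to $j+1$, and $|\alpha_+(U_j)|$ at least doubles. Since $U_0\neq0$, there is a $j$ for which \eqref{cone} holds and $\|U_{j+1}\|_2>\varsigma$. For this $j$ we have $|\alpha_+(U_j)|\gtrsim\varsigma$, which contradicts \eqref{upper}.

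\emph{Continuity.} Suppose that $h_j\to h$ in $X$ and that $a_*(h_j)\to a$ along a subsequence. By continuous dependence, the solution with data $W+h+aY_+$ is $\delta$-trapped. By uniqueness, $a=a_*(h)$.
\end{proof}

\end{document}
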